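\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ini}{in}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\cO{\mathcal{O}}
\def\n{\mathfrak{n}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{Conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}
\newtheorem{Exa}[thm]{Example}

\begin{document}

\title{Lang--Weil bounds below $q=d^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lang--Weil bound produces $\mathbb{F}_q$-points on a geometrically irreducible hypersurface $X$ of degree $d$ only when $q$ is about $d^4$ or larger. We prove that for $q$ prime and $j\leq\dim X$, the range $q\gg d^{2+2/j}$ suffices, whatever the singularities, unless $X$ is covered by subvarieties of some codimension $c<j$ and degree less than $d^{1-c/j}$. This follows from a lower bound, valid over every finite field, in which $(d-1)(d-2)$ is replaced by a geometric coefficient of optimal order. The proof applies the Hodge index theorem to divisors concentrated near the diagonal and near the graph of Frobenius.
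\end{abstract}

\section{Introduction}

Throughout, $X\subset\A^n_{\F_q}$ is a geometrically irreducible hypersurface, $d$ is its degree, $r=n-1\geq1$ is its dimension, and $p$ is the characteristic. The estimate of Lang and Weil \cite{LW} reads
\begin{equation}
\big||X(\F_q)|-q^{r}\big|\leq (d-1)(d-2)q^{r-1/2}+C_{d,n}\,q^{r-1}.
\label{eq:LW}
\end{equation}
It gives a nontrivial lower bound only when $q>(d-1)^2(d-2)^2$. Here is what is known about its range of validity.

\begin{description}
\item[a)] The value $C_{d,n}=5d^{13/3}$ is admissible, by Cafure and Matera \cite{CM}.
\item[b)] For $q>15d^{13/3}$, Slavov \cite{Slavov} reduces $C_{d,n}$ to $5$ in the upper bound and to $d+0.6$ in the lower bound. He conjectures that $X(\F_q)\neq\emptyset$ once $q>d^4+o(d^4)$.
\item[c)] The Betti number bounds of Wan and Zhang \cite{WZ} give $C_{d,n}=O_n(d^3)$.
\item[d)] If the projective closure of $X$ is smooth, Deligne's theorem \cite{Deligne} gives points as soon as $q\gg d^{2+2/r}$. There are versions for hypersurfaces with a small singular locus \cite{Hooley,GL,MPP}. They do not improve the first error term in \eqref{eq:LW} when $X$ is singular in codimension one.
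\end{description}

Some hypothesis is needed to get below $d^4$: over $\F_{m^4}$, the Hermitian curve $y^m+y=x^{m+1}$ has only $m^3$ points, and cylinders over it give examples in every dimension. These cylinders are covered by linear spaces. We show that over a prime field, a shortage of points beyond Deligne's range always forces a covering by subvarieties of small degree.

For $1\leq c\leq r$, let $\delta_c$ be the least degree of an irreducible subvariety of codimension $c$ in $X$ through a general point (precisely, through the geometric generic point). Put
\[T(X)=\max_{1\leq c\leq r}\,(d/\delta_c)^{1/c}.\]
Since $\delta_r=1$, we have $d^{1/r}\leq T(X)\leq d$. From now on, the letter $C$ and the constants implied by $O$, $\ll$ and $\asymp$ depend only on $n$.

\begin{thm}
If $q=p$ is prime, then
\[|X(\F_p)|\geq p^r-C\,d\,T(X)\,p^{r-1/2}.\]
\label{thm:prime}
\end{thm}

\begin{Cor}
Let $2\leq j\leq r$ and let $q=p\geq Cd^{2+2/j}$. Then either $|X(\F_p)|\geq p^r/2$, or $X$ is covered by subvarieties of some codimension $c<j$ and degree less than $d^{1-c/j}$.
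\label{cor:inverse}
\end{Cor}

For $j=r$ this is the range in d), with no assumption on the singularities.

Theorem \ref{thm:prime} comes from a bound over arbitrary finite fields. Define $\tau(X)$ so that $d\,\tau(X)$ is the largest order of vanishing, at a general point of $X$, of a polynomial of degree at most $d$ that is not identically zero on $X$. We have $1\leq\tau(X)\leq d$ by B\'ezout's theorem.

\begin{thm}
For every $q$,
\[|X(\F_q)|\geq q^r-C\,d\,\tau(X)\,q^{r-1/2}.\]
The same bound holds for the number of smooth $\F_q$-points.
\label{thm:main}
\end{thm}

\begin{thm}
We always have $T(X)\ll\tau(X)$. If $p>d^2$, then $\tau(X)\leq 4r^2\,T(X)$.
\label{thm:tau}
\end{thm}

\begin{Exa}[Optimality of the coefficients]
Let $e_1\geq\dots\geq e_r\geq4$ and $d=e_1\cdots e_r$. Take any polynomial $h$ of degree at most $d/2$ with $h(0)=1$, and let $X$ be given by
\[y^d=x_1\,x_2^{e_1}\,x_3^{e_1e_2}\cdots x_r^{e_1\cdots e_{r-1}}\;h(x_1,\dots,x_r).\]
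It is geometrically irreducible by Eisenstein's criterion, and singular in codimension one if $r\geq2$. Rescaling the variables degenerates $X$ to the hypersurface $X_0$ with $h=1$, so $\tau(X)\leq\tau(X_0)$ by semicontinuity. Now $X_0$ is parametrized birationally by $y=z_r$ and $x_i=z_i^{e_i}/z_{i-1}$, where $z_0=1$. Clearing denominators gives $\tau(X_0)\leq e_1+r$. In particular, if the $e_i$ are equal, then $X$ has at least $q^r/2$ points whenever $q\geq Cd^{2+2/r}$.

Suppose next that $p\nmid e_1$ and that $h=h(x_1)$ is squarefree of degree $\lfloor d/2\rfloor$. Then $X$ is birational to the product of $\A^{r-1}$ with the curve $z^{e_1}=x_1h(x_1)$, whose genus is $\gg de_1$. Over large extensions for which the Frobenius eigenvalues of this curve have small argument, we get $q^r-|X(\F_q)|\gg de_1q^{r-1/2}$. Hence the coefficients $d\,\tau(X)$ and $d\,T(X)$ have the best possible order for a bound valid over all extensions, throughout the range from $d^{1+1/r}$ to $d^2$.
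\end{Exa}

We turn to two-sided estimates.

\begin{thm}
For every $q$,
\[\big||X(\F_q)|-q^r\big|\ll d\,\tau(X)\,q^{r-1/2}+d^3q^{r-1}.\]
\label{thm:twosided}
\end{thm}

The next statement says that over prime fields, only curves can obstruct the asymptotic formula in the range between $d^3$ and $d^4$.

\begin{thm}
Assume that $q$ is prime or that $p>d^2$. If $X$ has no dominant rational map over $\overline{\F}_q$ to a curve of geometric genus greater than $d^{3/2}$, then
\[\big||X(\F_q)|-q^r\big|\ll d^{3/2}q^{r-1/2}+d^3q^{r-1}.\]
\label{thm:curves}
\end{thm}

\begin{Rem}
Below $q=d^3$ we obtain the expected main term only in the lower bound. We also do not know whether $\tau(X)$ can be replaced by $T(X)$ in small characteristic. The following would settle both points.
\end{Rem}

\begin{Conj}
For every $q$, we have $\big||X(\F_q)|-q^r\big|\ll d\,T(X)\,q^{r-1/2}$.
\end{Conj}

The arguments in \cite{CM,Slavov} apply Weil's bound to plane sections of $X$, and so inherit the coefficient $(d-1)(d-2)$. We work on $X\times X$, as in the proof of Weil's bound by the Hodge index theorem \cite{Gro}. On a blow-up of $X\times X$ we construct divisor classes of bidegree $O(d\tau(X),1)$ whose product places a fixed proportion of its mass on the diagonal. Their Frobenius pullbacks have bidegree $O(q,d\tau(X))$ and do the same for the graph of Frobenius. When $q$ is much larger than $(d\tau(X))^2$, the Hodge index theorem forces the two products to behave like independent events. They must therefore overlap, and they can do so only at rational points.

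Several ingredients have precedents. Auxiliary polynomials of unbalanced bidegree are those of the Stepanov--Bombieri method \cite{Bombieri}. Concentration of mass on the diagonal is due to Demailly and P\u{a}un \cite{DP} in K\"ahler geometry, and Lemma \ref{Lem:glue} imitates the gluing of plurisubharmonic functions by maxima. Lemma \ref{Lem:weights} is a characteristic-free relative of the infinitesimal successive minima of Fulger and Lozovanu \cite{FL}. Theorem \ref{thm:tau} adapts to characteristic $p$ the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}; see also \cite{KS}.

\section{A collection of auxiliary polynomials}

We may assume that $d\geq2$. We work over $k=\overline{\F}_q$ and write $K=k(X)$, $\tau=\tau(X)$ and $\rho=d\tau$. Let $f$ be an equation of $X$. After permuting the variables, $J=\partial f/\partial x_n$ is nonzero on $X$. Let $R_m\subset K$ consist of the restrictions of polynomials of degree at most $m$. For $m\geq d$,
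\begin{equation}
\dim R_m=\sum_{j=0}^{d-1}\binom{m-j+r}{r}\asymp d\,m^r.
\label{eq:hilbert}
\end{equation}
For $a\in\N^r$, let $D^a$ be the Hasse derivative on $K$ with respect to the separating transcendence basis $x_1,\dots,x_r$.

\begin{Lem}
We have $J^{2|a|}D^aR_m\subset R_{m+2d|a|}$.
\label{Lem:denominators}
\end{Lem}

\begin{proof}
Expand $f(x_1+J^2u_1,\dots,x_r+J^2u_r,x_n+Jz)=0$ and divide by $J^2$. The result has the form $z=\sum c_{a,j}u^az^j$, summed over $2|a|+j\geq2$, with $c_{a,j}\in R_{d(2|a|+j-1)}$. By induction, the solution $z\in K[[u]]$ without constant term has its $u^a$-coefficient in $R_{d(2|a|-1)}$. Now substitute into a polynomial of degree at most $m$.
\end{proof}

Use coordinates $(x,y)$ on $X\times X$ and put $t_i=x_i-y_i$. Let $\cO$ be the local ring at the generic point of the diagonal. It is regular with parameters $t_1,\dots,t_r$, and it contains two copies $K_x$ and $K_y$ of its residue field $K$. We let $D^a$ act on the variable $x$. Every $s\in\cO$ has an expansion
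\begin{equation}
s=\sum_{a\in\N^r}\sigma_a(y)\,t^a,\qquad \sigma_a(y)=(D^as)(y,y),
\label{eq:Taylor}
\end{equation}
which may be differentiated term by term. Given a monomial order, let $\ini(s)$ be the least $a$ with $\sigma_a\neq0$. The space $V_m=K_x\otimes R_m\subset\cO$ is stable under each $D^a$, and it has exactly $\dim R_m$ initial exponents. By definition, $d\tau$ is the largest order in $\cO$ of a nonzero element of $V_d$.

The following holds in every characteristic, because $D^{a'}t^a=t_i^{a_i}$:
\begin{equation}
\text{if }\ini(s)=a\text{ and }a'=a-a_i\mathbf e_i,\text{ then }\ini(D^{a'}s)=a_i\mathbf e_i.
\label{eq:drop}
\end{equation}

\begin{Lem}
There are powers of two $\mu_1,\dots,\mu_r\in[1,\tau]$ with the following properties, where $P=\mu_1\cdots\mu_r$ and the weight of $t^a$ is $w(a)=\sum a_i/\mu_i$.
\begin{description}
\item[(i)] $P\asymp d$.
\item[(ii)] If $m$ is large and $w(a)\leq m$, then some element of $V_{2m}$ equals $t^a$ modulo monomials of weight greater than $m$.
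\item[(iii)] For $l\geq1$, every nonzero element of $V_l$ involves a monomial of weight $O(l)$.
\end{description}
\label{Lem:weights}
\end{Lem}

\begin{proof}
Use the graded lexicographic order, and let $m_i$ be the largest $i$-th coordinate occurring in $\ini(V_d)$. Since $t_i^d\in V_d$, we have $d\leq m_i\leq d\tau$. Also $\prod(m_i+1)\geq\dim R_d\gg d^{r+1}$. Let $\mu_i$ be the largest power of two not exceeding $m_i/d$. Then $P\gg d$.

By \eqref{eq:drop}, $m_i\mathbf e_i\in\ini(V_d)$, and clearly $\mathbf e_i\in\ini(V_1)$. Taking products, we realize any $a$ as an initial exponent in degree at most $w(a)+\sum m_i$. So for large $m$, the set $\Sigma_m=\{a:w(a)\leq m\}$ lies in $\ini(V_{2m})$. Elements with these initial exponents are $K_x$-linearly independent modulo monomials of weight greater than $m$. Counting dimensions gives (ii). Since $|\Sigma_m|\gg Pm^r$, we also get $P\ll d$ from \eqref{eq:hilbert}, which proves (i).

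For (iii), use an order refining $w$. Let $s\in V_l$ have initial exponent $a$ with $w(a)=\theta l>0$. Take $m$ large and choose $j$ with $m<jw(a)\leq2m$. The sets $\Sigma_m+ija$, for integers $0\leq i\leq\theta$, are disjoint. Multiplying the elements in (ii) by $s^{ij}$ shows that they lie in $\ini(V_{4m})$. Thus $\theta Pm^r\ll dm^r$, and so $\theta\ll1$.
\end{proof}

Renumber so that $\mu_r$ is the largest $\mu_i$, and set $\mu_n=\mu_r$. Fix a large integer $l\geq d$.

\begin{Lem}
For each $i\leq r$ there are an integer $N_i\asymp l\mu_i$ and a polynomial $s_i\in R_{C\rho l}\otimes R_l$ whose expansion involves $t_i^{N_i}$, and involves only monomials $t^a$ with
\begin{equation}
\mu_i\,w(a)\geq N_i+|a_i-N_i|.
\label{eq:gap}
\end{equation}
\label{Lem:aux}
\end{Lem}

\begin{proof}
Use an order refining the weight $w(a)+a_i/\mu_i$. The $k$-space $R_{\rho l}\otimes R_l$ has dimension $\gg d^2\rho^rl^{2r}$. By Lemma \ref{Lem:weights}(iii), its initial exponents $a$ satisfy $a_j\ll l\mu_j$ for all $j$, and hence $d|a|\ll\rho l$. For each such $a$, Lemma \ref{Lem:denominators} confines the coefficient $\sigma_a$ to a $k$-space of dimension $O(d\rho^rl^r)$. Therefore there are $\gg dl^r\gg Pl^r$ distinct initial exponents. One of them, say $a=\ini(s)$, must have $a_i\gg l\mu_i$.

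Put $N_i=a_i$ and $s_i=J(x)^{2|a'|}D^{a'}s$, with $a'$ as in \eqref{eq:drop}. Then $\ini(s_i)=N_i\mathbf e_i$. So every exponent $a$ occurring in $s_i$ satisfies $\mu_iw(a)+a_i\geq2N_i$. Together with $\mu_iw(a)\geq a_i$, this is \eqref{eq:gap}.
\end{proof}

\section{A tube around the diagonal}

Let $\overline X$ be the projective closure of $X$. A \emph{divisor} will mean a $\mathbb Q$-Cartier divisor on a normal projective variety mapping birationally to $\overline X\times\overline X$. We identify a divisor with its pullbacks to higher models. It is determined by its orders along the divisorial valuations $v$ of $k(X\times X)$, so we treat it as a function of $v$. Writing $\log|u|=-v(u)$, the function $\log|u|$ is a principal divisor. The two hyperplanes at infinity are
\[H_1=\log\max(1,|x_1|,\dots,|x_n|),\qquad H_2=\log\max(1,|y_1|,\dots,|y_n|).\]

The maximum of two divisors $D_1,D_2$ is a divisor. Indeed, after scaling, blow up the fractional ideal $\mathcal O(D_1)+\mathcal O(D_2)$. On the resulting model, $\max(D_1,D_2)$ coincides near each point with $D_1$ or with $D_2$. The effective divisors $\max(D_1,D_2)-D_i$ thus have disjoint supports, and no curve lies in both. It follows that \emph{a maximum of nef divisors is nef}.

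Put $L=\rho H_1+H_2$. Call a divisor $M$ \emph{small} if it is nef and $CL-M$ is numerically equivalent to an effective divisor. Define
\[G=\max_{i\leq n}\mu_i\log|t_i|,\qquad g=-G,\qquad \beta=dH_1-\log|J(x)|.\]
Then $G$ is nef, $g$ measures proximity to the diagonal, and $\beta\geq H_1\geq0$. Let $G_0=-g_0$ be the same maximum taken over $i\leq r$ only.

Let $N=\max N_i$ and $s_{ij}=D^{j\mathbf e_i}s_i$. By Lemma \ref{Lem:denominators}, there is a constant $C_1\geq1$ such that $J(x)^{2N}s_{ij}\in R_{C_1\rho l}\otimes R_l$ for $j\leq N_i$. Omitting the $s_{ij}$ that vanish, set
\begin{align*}
U&=\frac1l\,\max_{i\leq r,\ j\leq N_i/2}\log|J(x)^{2N}s_{ij}|,\\
\phi_0&=L+\tau\beta+\sum_{i\leq r}\Big(C_1L-\frac1l\log|J(x)^{2N}s_{iN_i}|\Big).
\end{align*}
The divisor $U$ is nef and $U\leq C_1L$. Each summand of $\phi_0$ is effective and small, and is defined on $\overline X\times\overline X$. The support of $\phi_0$ does not contain the diagonal, because $s_i$ involves $t_i^{N_i}$.

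\begin{Lem}
There are positive rational numbers $\varepsilon<1$ and $\lambda\leq\Lambda$, depending only on $n$, such that $\lambda g\leq-U\leq\Lambda g$ at every valuation where $\phi_0<\varepsilon g$.
\label{Lem:tube}
\end{Lem}

\begin{proof}
Fix such a valuation, with $\varepsilon$ sufficiently small. We first check that \eqref{eq:Taylor} is valid in the completion. We have $\log|t_i|\leq-g/\tau<-4\beta$ for all $i\leq n$, so $H_1=H_2$ and $|J(x)|=|J(y)|$. For $u\in R_m$, Lemma \ref{Lem:denominators} gives
\begin{equation}
\log|(D^au)(y)|\leq mH_1+2|a|\beta.
\label{eq:coefficients}
\end{equation}
Hence the Taylor series at $y$ converge. They define a point $x'$ of $X$ with $x_i'=x_i$ for $i\leq r$ and
\begin{equation}
\log|x_n'-y_n|\leq3\beta+\max_{i\leq r}\log|t_i|.
\label{eq:last}
\end{equation}
Thus $\log|x_n'-x_n|<-\beta$. If $x'\neq x$, the term $J(x)(x_n'-x_n)$ would strictly dominate the expansion of $f(x')-f(x)=0$. So $x'=x$, as required. Now \eqref{eq:last} also shows that $g\leq g_0\leq g+3\tau\beta\leq2g$.

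Fix $i\leq r$ and put $\nu=g_0/\mu_i$, so that $\log|t_i|\leq-\nu$ and $N_i\nu\asymp lg$. Collect the powers of $t_i$ in \eqref{eq:Taylor} to write $s_i=Q(t_i)$, where $Q(z)=\sum\alpha_jz^j$. Then $s_{ij}$ is the $j$-th Hasse derivative of $Q$ at $t_i$. We have $\rho H_1\leq\varepsilon g$ and $|a|\beta\leq\varepsilon g\,w(a)$. Therefore \eqref{eq:gap} and \eqref{eq:coefficients} give
\begin{align}
\log|\alpha_j|-j\nu&\leq O(\varepsilon lg)-(1-2\varepsilon)\big(N_i+|j-N_i|\big)\nu\notag\\
&\leq-\big(0.99N_i+\tfrac12|j-N_i|\big)\nu.
\label{eq:Newton}
\end{align}
The definition of $\phi_0$ similarly gives
\[\big|\log|J(x)^{2N}|\big|\leq0.01N_i\nu,\qquad \log|s_{iN_i}|\geq-0.01N_i\nu.\]

Let $\omega=\max_j(\log|\alpha_j|-j\nu)$. Then $\log|s_{ij}|\leq\omega+j\nu$ for all $j$. For $j\leq N_i/2$ this is at most $-0.49N_i\nu$, by \eqref{eq:Newton}. As $i$ was arbitrary, $U\leq-\lambda g$ for a suitable $\lambda$.

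For the other inequality, choose $i\leq r$ with $\log|t_i|=-\nu$. Taking $j=N_i$ gives $\omega\geq-1.01N_i\nu$. By \eqref{eq:Newton}, the maximum defining $\omega$ is attained only when $|j-N_i|\leq0.04N_i$. Divide $Q(t_iz)$ by a coefficient of largest absolute value and reduce to the residue field. We obtain a power of $z$ times a nonzero polynomial of degree at most $0.08N_i$. Its order of vanishing $j$ at $z=1$ is thus less than $N_i/2$. For this $j$ we have $\log|s_{ij}|=\omega+j\nu\geq-1.01N_i\nu$. Hence $U\geq-\Lambda g$ for a suitable $\Lambda$.
\end{proof}

The polynomials $s_{ij}$ may have many common zeros away from the diagonal. The next lemma removes their influence.

\begin{Lem}
There is a small divisor $\phi\geq\tau\beta$ on $\overline X\times\overline X$, whose support does not contain the diagonal, such that
\[\psi=\max(g-\phi,0)\]
is a difference of two small divisors.
\label{Lem:glue}
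\end{Lem}

\begin{proof}
Put $\phi_1=\phi_0/\varepsilon$ and $\phi=(4\Lambda/\lambda)\phi_1$. For $\gamma$ equal to $g$ or to $\min(g,\phi)$, define
\begin{gather*}
\Psi_\gamma=-\tfrac{\lambda}{2}\gamma-\Lambda\phi_1,\qquad
\theta_\gamma=\max\Big(0,\,\min\big(\Psi_\gamma-U,\;2\Lambda(g-\phi_1)\big)\Big),\\
M_\gamma=U+\theta_\gamma+3\Lambda\phi_1.
\end{gather*}
Where $g\leq\phi_1$ we have $\theta_\gamma=0$. Where $g>\phi_1$, we have $\gamma\geq0$, and Lemma \ref{Lem:tube} gives
\begin{equation}
\Psi_\gamma-U\leq\Lambda(g-\phi_1)<2\Lambda(g-\phi_1).
\label{eq:strict}
\end{equation}
So $\theta_\gamma=\max(0,\Psi_\gamma-U)$ there. In particular $M_\gamma\leq C_1L+3\Lambda\phi_1$ everywhere.

We claim that $M_\gamma$ is nef. On a high enough model, $\theta_\gamma$ coincides near each point of its support with $\Psi_\gamma-U$ or with $2\Lambda(g-\phi_1)$. The second option is excluded by \eqref{eq:strict}, applied to a component of $\theta_\gamma$ through that point. Hence near this support,
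\[M_\gamma=\Psi_\gamma+3\Lambda\phi_1=\tfrac{\lambda}{2}(\phi-\gamma).\]
The divisor $\phi-\gamma$ is $G+\phi$ or $\max(G+\phi,0)$, and both are nef. So $M_\gamma$ has nonnegative degree on curves inside the support of $\theta_\gamma$. It has nonnegative degree on all other curves because $U+3\Lambda\phi_1$ is nef. Thus both divisors $M_\gamma$ are small.

They agree where $g\leq\phi$. Where $g>\phi$, we have $\Psi_\gamma-U\geq\frac\lambda2g-\Lambda\phi_1>0$, so $M_\gamma=\frac\lambda2(\phi-\gamma)$ for both choices of $\gamma$. Their difference is therefore $\frac\lambda2\psi$.
\end{proof}

\section{Intersection estimates}

We use the Hodge index theorem in the following form, valid in all characteristics \cite[\S1.6]{Laz}. If $\Omega$ is a product of $\dim W-2$ nef classes on an irreducible projective variety $W$, then the form $(D,D')\mapsto D\cdot D'\cdot\Omega$ has at most one positive eigenvalue.

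\begin{Lem}
Let $\dim W=2r$, and let $A,B$ be nef real classes with $A^{r+1}\equiv B^{r+1}\equiv0$ and $A^rB^r>0$. Let $0<\eta\leq1$. For $1\leq i\leq r$, let $M_i$ and $M_i'$ be nef classes such that the classes $C(B+\eta A)-M_i$ and $C(A+\eta B)-M_i'$ are effective. Put $\alpha=M_1\cdots M_r$ and $\alpha'=M_1'\cdots M_r'$. Then
\[\alpha\cdot\alpha'=\frac{(\alpha\cdot A^r)(\alpha'\cdot B^r)}{A^rB^r}+O(\eta\,A^rB^r).\]
\label{Lem:independence}
\end{Lem}

\begin{proof}
Scale the intersection form so that $A^rB^r=1$. Since $M_i=(M_i+B)-B$, multilinearity lets us assume that each $M_i-B$ is nef, and likewise each $M_i'-A$. Products of nef classes are monotone, so the numbers
\[\Pi_{ij}=M_1\cdots M_i\,B^{r-i}\cdot M_1'\cdots M_j'\,A^{r-j}\]
are all $\asymp1$. For the same reason, a product with $r+1$ factors among $B$ and the $M_i$, and $r-1$ factors among $A$ and the $M_j'$, is $\ll(B+\eta A)^{r+1}(A+\eta B)^{r-1}\ll\eta$. The same holds with the roles exchanged.

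For $1\leq i,j\leq r$, take $\Omega=M_1\cdots M_{i-1}B^{r-i}M_1'\cdots M_{j-1}'A^{r-j}$. The Gram matrix of $B,M_i,A,M_j'$ is
\[\begin{pmatrix}0&Y\\Y^{\mathsf T}&0\end{pmatrix}+O(\eta),\qquad
Y=\begin{pmatrix}\Pi_{i-1,j-1}&\Pi_{i-1,j}\\\Pi_{i,j-1}&\Pi_{ij}\end{pmatrix}.\]
Both singular values of $Y$ are eigenvalues of the block matrix. By the Hodge index theorem, the smaller one is $O(\eta)$. Thus $\det Y=O(\eta)$, that is,
\[\frac{\Pi_{ij}\,\Pi_{i-1,j-1}}{\Pi_{i-1,j}\,\Pi_{i,j-1}}=1+O(\eta).\]
Multiplying over all $i$ and $j$ gives $\Pi_{rr}\Pi_{00}=(1+O(\eta))\,\Pi_{r0}\Pi_{0r}$.
\end{proof}

Consider the morphism $\Phi(x,y)=(y,x^{(q)})$ of $\overline X\times\overline X$, where $x^{(q)}=(x_1^q,\dots,x_n^q)$. It has degree $q^r$. Denote pullback by $\Phi$ with a prime, so that
\[H_1'=H_2,\qquad H_2'=qH_1,\qquad t_i'=y_i-x_i^q.\]
Fix a model $W$ on which all our divisors and their pullbacks are defined. Let $X^\circ=\{J\neq0\}\subset X$.

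\begin{Lem}
We have $\psi\cdot G^{r-1}\cdot\psi'\cdot G'^{\,r-1}\leq P^2\,|X^\circ(\F_q)|$.
\label{Lem:local}
\end{Lem}

\begin{proof}
Take a valuation centered at a common point of the supports of $\psi$ and $\psi'$. Then $g>\tau\beta$ and $g'>\tau\beta'$. In particular all $|t_i|$ and $|t_i'|$ are less than $1$. Since $t_i+t_i'=x_i-x_i^q$, the points $x$ and $y$ are integral and reduce to the same $z\in X(\F_q)$. Moreover $|t_i|<|J(x)|$ and $|t_i'|<|J(y)|=|J(x)|$, so that
\[|x_i-z_i|=|x_i-x_i^q|<|J(x)|\qquad(i\leq n).\]
Hence $J(z)\neq0$. The two supports therefore meet only above the points $(z,z)$ with $z\in X^\circ(\F_q)$.

At such a point, $t_1,\dots,t_r,t_1',\dots,t_r'$ are local parameters and $t_n\in(t_1,\dots,t_r)$. So $G=G_0$ and $G'=G_0'$ nearby, and we may make these replacements in the product. The class $G_0^{r-1}G_0'^{\,r-1}$ is that of a general fiber of
\[\big([t_1^{\mu_1}:\dots:t_r^{\mu_r}],\,[t_1'^{\,\mu_1}:\dots:t_r'^{\,\mu_r}]\big)\colon W\longrightarrow\P^{r-1}\times\P^{r-1}.\]
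No component of this fiber lies in the exceptional locus or in the support of one of our divisors. Since $\mu_i$ divides $\mu_r$, its equations factor into equations of the form
\[t_i=\zeta_it_r^{\mu_r/\mu_i},\qquad t_i'=\zeta_i't_r'^{\,\mu_r/\mu_i}\qquad(i<r).\]
Thus at most $(P/\mu_r)^2$ components, counted with multiplicity, have an image passing through $(z,z)$. Each of these images is a surface smooth at $(z,z)$, with local parameters $t_r,t_r'$.

It remains to show that on a resolution of such a component, the part of $\psi\cdot\psi'$ above $(z,z)$ is at most $\mu_r^2$. Work above a neighborhood of $(z,z)$. There $E=g$ and $E'=g'$ are the pullbacks of $\mu_r\{t_r=0\}$ and $\mu_r\{t_r'=0\}$, so $E\cdot E'=\mu_r^2$. Write $\psi=E-\chi$ and $\psi'=E'-\chi'$, with $0\leq\chi\leq E$ and $0\leq\chi'\leq E'$. Then
\[\psi\cdot\psi'=\mu_r^2-E\cdot\chi'-\chi\cdot\psi'.\]
On a curve contracted to $(z,z)$, the divisors $E$, $E'$ and $\phi'$ have degree zero, while $\psi'=\max(G'+\phi',0)+E'-\phi'$ has nonnegative degree. The remaining components of $\chi'$ and $\chi$ meet $E$ and $\psi'$, respectively, in finitely many points. So both subtracted terms are nonnegative.
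\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\eta=\rho/\sqrt q$. We may assume that $\eta\leq1$. Let $\alpha=\psi\cdot G^{r-1}$. Near the support of $\psi$ we have $G=-\psi-\phi$, so
\[\alpha=\psi\cdot(-\psi-\phi)^{r-1}.\]
By Lemma \ref{Lem:glue}, $\alpha$ is a signed sum of $O(1)$ products of $r$ small divisors.

We compute $\alpha\cdot H_1^r$ on the generic fiber of the first projection. There $g>0$ only above the diagonal point, near which $\phi=0$. So $\psi$ is the exceptional divisor of the ideal $(t_1^{\mu_1},\dots,t_r^{\mu_r})\subset\cO$, and $\psi\cdot(-\psi)^{r-1}$ is the multiplicity $P$ of that ideal. By the projection formula,
\[\alpha\cdot H_1^r=dP,\qquad \alpha'\cdot H_2^r=q^rdP.\]

Take $A=\sqrt q\,H_1$ and $B=H_2$. Then
\[L=B+\eta A,\qquad L'/\sqrt q=A+\eta B,\qquad A^rB^r=q^{r/2}d^2.\]
Apply Lemma \ref{Lem:independence} to the terms of $\alpha$ and of $q^{-r/2}\alpha'$. We obtain
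\[\alpha\cdot\alpha'=P^2q^r+O(\eta\,d^2q^r).\]
Since $P\gg d$, Lemma \ref{Lem:local} gives $|X^\circ(\F_q)|\geq q^r-O(\eta q^r)$. The points of $X^\circ$ are smooth.
\end{proof}

\section{Geometric and two-sided versions}

\begin{Lem}
Let $(R,\n)$ be a Noetherian local ring of characteristic $p$. Let $\partial_1,\dots,\partial_e$ be derivations of $R$, and let $u_1,\dots,u_e\in\n$ be such that $(\partial_iu_j)$ is the identity matrix modulo $\n$. Suppose that every composition of at most $m$ of the $\partial_i$ maps the ideal $I$ into $\n$. Then
\[\length(R/I)\geq\#\{a\in\{0,\dots,p-1\}^e:|a|\leq m\}.\]
\label{Lem:length}
\end{Lem}

\begin{proof}
Let $j\leq m$, and suppose that $\sum c_au^a\in I+\n^{j+1}$, summed over the listed $a$ with $|a|=j$. Applying $\partial^a$ gives $a!\,c_a\in\n$, so $c_a\in\n$. These $u^a$ are therefore independent in $(\n^j+I)/(\n^{j+1}+I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
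We view $\cO$ as the local ring of $X_{K_x}$ at the diagonal point.

Let $Z$ be a subvariety of codimension $c$ through this point, over an algebraic closure of $K_x$. For an order refining $w$, the initial ideal of $Z$ has dimension $r-c$. So there are $r-c$ of the variables $t_i$ such that no monomial in them lies in the initial ideal. By Lemma \ref{Lem:weights}(ii), the Hilbert function of $Z$ in large degree $2m$ is $\gg m^{r-c}P/\tau^c$. Thus $\deg Z\gg d/\tau^c$, and $T(X)\ll\tau$.

Now let $p>d^2$. We may assume that $\tau\geq4r^2$. Take $s\in V_d$ of order $d\tau$, and put $m=\lfloor(d\tau-1)/r\rfloor$. Then $d\tau/(2r)\leq m<p$. For $0\leq j\leq r$, let $I_j$ be the ideal on $X_{K_x}$ generated by the polynomials $D^as\in V_d$ with $|a|\leq jm$. The zero sets of these $r+1$ ideals are nested, contain the diagonal point, and have local dimension between $0$ and $r-1$ there. So two consecutive ones, say for $I_j$ and $I_{j+1}$, share an irreducible component $Z$ through that point.

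Let $c$ be the codimension of $Z$. Let $\mathfrak p\subset\cO$ be its ideal, and let $R=\cO_{\mathfrak p}$ have maximal ideal $\n$ and residue field $\kappa$. Apply the refined B\'ezout theorem \cite[\S12.3]{Fulton} to $f$ and $c$ general linear combinations of the generators of $I_j$. This gives
\[\length(R/I_j)\cdot\deg Z\leq d^{1+c}.\]
The module $\Omega_{R/K_y}$ is free, with basis dual to the $D^{\mathbf e_i}$. Let $c'\leq c$ be the rank of $\n/\n^2\to\Omega_{R/K_y}\otimes\kappa$, and put $e=c-c'$. Since $I_{j+1}\subset\n$, Lemma \ref{Lem:length} applies to $c'$ suitable $R$-linear combinations of the $D^{\mathbf e_i}$. It gives $\length(R/I_j)\geq\binom{m+c'}{c'}\geq(m/r)^{c'}$. Hence
\begin{equation}
\deg Z\leq d^{1+e}\,(2r^2/\tau)^{c'}.
\label{eq:degree}
\end{equation}

We claim that $\deg Z\geq p^e$. The extension $\kappa/K_y$ has transcendence degree $r-c$, whereas $\dim\Omega_{\kappa/K_y}=r-c'$. Let $R^*$ be any local ring of $\kappa\otimes_{K_y}\overline K_y$. Its module of differentials over $\overline K_y$ is free of rank $r-c'$, and that of its residue field has dimension $r-c$. So $e$ elements of the maximal ideal have differentials forming part of a basis. Lemma \ref{Lem:length}, with $I=0$, gives $\length R^*\geq p^e$.

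Now $\cO/\mathfrak p$ is the local ring, at a rational point, of an integral $K_y$-variety with function field $\kappa$. Its multiplicity is unchanged on extending scalars to $\overline K_y$, after which every component has generic length at least $p^e$. So this multiplicity is at least $p^e$. The same ring is the local ring of $Z$ at a $K_x$-rational point, so its multiplicity is at most $\deg Z$. This proves the claim.

If $e\geq1$, the claim and \eqref{eq:degree} give $p^e\leq d^{1+e}\leq d^{2e}$, a contradiction. Thus $e=0$ and $\delta_c\leq\deg Z\leq d\,(2r^2/\tau)^c$. It follows that $\tau\leq2r^2\,T(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime} and Corollary \ref{cor:inverse}]
The theorem is trivial for $p\leq d^2$. For $p>d^2$ it follows from Theorems \ref{thm:main} and \ref{thm:tau}. In the corollary, if $C$ is large and $|X(\F_p)|<p^r/2$, then $T(X)>d^{1/j}$. So $1\leq\delta_c<d^{1-c/j}$ for some $c$, and this forces $c<j$.
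\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twosided}]
By \cite[Theorem 1.2.2]{WZ}, a hypersurface of degree at most $d$ in $\A^{j+1}$ has total compactly supported $\ell$-adic Betti number at most $(d+1)^{j+1}$. As in \cite[\S4.2]{WZ}, the weak Lefschetz theorem for general linear sections then gives
\[\dim H_c^{2r-j}(X_k,\mathbb Q_\ell)\leq(d+1)^{j+1}.\]
By Deligne \cite{Deligne}, each Frobenius eigenvalue on $H_c^i$ has absolute value $q^{i'/2}$ for an integer $i'\leq i$. Let $b$ be the number of eigenvalues of absolute value $q^{r-1/2}$. For $q\geq d^2$, the trace formula yields
\begin{equation}
\big||X(\F_q)|-q^r\big|\leq b\,q^{r-1/2}+O(d^3q^{r-1}).
\label{eq:trace}
\end{equation}
For $q<d^2$, the same inequality follows from $|X(\F_q)|\leq dq^r$.

There are arbitrarily large $m$ for which the $m$-th powers of these $b$ eigenvalues all have argument in $[-\pi/4,\pi/4]$. For such large $m$ we have $|X(\F_{q^m})|\leq q^{mr}-\frac b2q^{m(r-1/2)}$. Since $\tau$ does not change under field extension, Theorem \ref{thm:main} gives $b\ll d\tau$.
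\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
The statement is trivial for $q\leq d^2$, so assume that $p>d^2$. If $T(X)\leq\sqrt d$, apply Theorems \ref{thm:tau} and \ref{thm:twosided}. Otherwise $\delta_1<\sqrt d$, and there is an irreducible divisor $Z$ of degree less than $\sqrt d$ through the geometric generic point.

Let $X\dashrightarrow\Alb X$ be the universal rational map to an abelian variety. Ghorpade and Lachaud \cite{GL} prove that $b=2\dim\Alb X$. The image of $Z$ lies in a translate of an abelian subvariety $B_0$ which is a quotient of $\Alb Z$. The dimension of $\Alb Z$ is at most the genus of a generic curve section of $Z$, and abelian subvarieties of $\Alb X$ are defined over $k$ by Chow's theorem (see \cite{Lang} for both facts). Thus $B_0$ is defined over $k$ and $\dim B_0\leq d$.

The map $X\dashrightarrow(\Alb X)/B_0$ contracts $Z$, so its image is a point or a curve. This image generates the quotient, which therefore has dimension at most $d^{3/2}$. Hence $b\leq4d^{3/2}$, and \eqref{eq:trace} completes the proof.
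\end{proof}

\end{document}
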